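# Nonlinear stability and Brownian motion of Archimedean spiral waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider spiral waves of reaction-diffusion systems in the plane which emit a periodic wave train, so that their linearization has no spectral gap. We prove that spectral stability implies nonlinear stability against small bounded perturbations, without any localization. The perturbed solution converges exponentially to a translated and rotated spiral on a disc which grows at any speed below the group velocity. We then add noise of amplitude $\sigma$ which is homogeneous over the whole plane. The spiral survives beyond the timescale $\sigma^{-2}$, its core converges to a planar Brownian motion with an explicit diffusion constant, and its far field is a delayed record of the motion of the core.

## 1. Introduction

Spiral waves are the standard example of a pattern with a noncommutative symmetry group. They occur in chemical reactions and in cardiac tissue, and are modelled by rigidly rotating solutions of
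$$\partial_tu=D\Delta u+f(u),\qquad x\in\mathbb R^2. \tag{1.1}$$
With spirals as a leading motivation, van Winden [25] extended the theory of stochastic orbital stability (see e.g. [10, 15]) to noncommutative groups. That theory requires the linearized dynamics to decay exponentially once finitely many symmetry modes are removed. This holds for localized rotating waves. It fails for *Archimedean* spirals, whose arms extend to infinity, and these are the spirals seen in experiments. For them, the passage from spectral to nonlinear stability was left open in the memoir of Sandstede and Scheel [19], even without noise.

We prove the following for spectrally stable Archimedean spirals of a general system (1.1):

- The spiral is Lyapunov stable in the supremum norm, and asymptotically stable modulo symmetry on linearly growing discs (Theorem 4.4).
- Under weak noise acting on the whole plane, it persists up to time $\sigma^{-2}|\log\sigma|$, and we describe the solution up to an error $o(1)$ (Theorem 4.6).
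- On the timescale $\sigma^{-2}$ its core performs a Brownian motion (Theorem 4.7).

As in [25], existence and spectral stability of the pattern are assumed. Our noise is additive. Our time horizon is long enough for the core to travel a distance of order one, but it is not exponential in $\sigma^{-2}$ as it is for localized patterns.

### 1.1. Spiral waves and the missing spectral gap

Constructions of Archimedean spirals can be found in [9, 13, 21], and their linear theory is developed in [19]. In the corotating frame, the essential spectrum touches the imaginary axis at every multiple of the frequency, so the symmetry eigenvalues are embedded in it. An exponential weight opens a gap, but the weight must allow growth at infinity, which is incompatible with the nonlinearity.

For this reason, the center manifold reduction in [20], the stability theorem in [5], and the stochastic results in [14, 25] all assume a gap. Without a gap, the closest results concern one-dimensional sources under localized perturbations [3, 4], and one-dimensional wave trains [17] and planar fronts [18] under bounded perturbations. In these problems the phase obeys a viscous Hamilton–Jacobi equation (see also [8]) whose quadratic term is critical and is handled by the Cole–Hopf transform. The phase equation of a spiral is anisotropic with a direction that varies in space, and no such transform is available.

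Brownian motion of spiral cores was found by formal and numerical arguments in [1], and observed experimentally in [23]. The mobility of the core is expressed through localized adjoint eigenfunctions, called response functions [6]. We are not aware of an earlier proof. Homogeneous noise on extended patterns is difficult already for planar waves, where [7] assumes a bounded cross-section.

### 1.2. Phase tracking

We track two phases. The *core phase* lies in the symmetry group. It is controlled in an exponentially weighted norm, as long as the far field remains close to a spiral. This pairing of a weighted with an unweighted estimate goes back to Pego and Weinstein [16].

The *local phase* $\theta(x)$ is the time shift of the spiral which fits the solution near $x$. As in [25], we restart the linearization after steps of fixed length, but we do so separately at every point. Since time shifts are exact symmetries, all errors are proportional to the variation of $\theta$ and to the error in shape, and never to $\theta$ itself. The Bloch decomposition of the wave train (as in [11, 22]) then gives a scalar recursion for $\theta$.

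This recursion has no maximum principle, since its kernel may change sign and its quadratic terms are nonlocal. Our main observation is that it has one up to summable errors, when viewed at time $n$ over $n^{2/3}$ steps. On this scale the phase is nearly affine. If its slope is small, the quadratic terms are negligible. Otherwise the phase lies below its supremum by more than they can add.

With noise, the quadratic terms accumulate to order one by time $\sigma^{-2}$. We show that they average to a constant shift of the frequency.

### 1.3. Outline

Section 2 fixes notation. Section 3 contains the assumptions and the linear theory. In Section 4 we introduce the two phases and state the main results. Section 5 discusses examples, and Section 6 contains the proofs. Estimates for wave trains are derived in Appendix A.

## 2. Preliminaries

### 2.1. Notation

The unknown $u$ is vector-valued and $D$ is symmetric and positive definite. The function $f$ is smooth, with bounded derivatives of all positive orders. For the deterministic result this boundedness is no restriction, since $f$ can be modified away from the range of the spiral.

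We write $\langle x\rangle=1+|x|$ and $e(x)=x/|x|$, with $e(0)=e_1$. The $L^2(\mathbb R^2)$ pairing is $(\cdot,\cdot)$. For a function $h$ on $\mathbb R^2$ we set
$$\operatorname{osc}h(x)=\sup_{|y-x|\le1}|h(y)-h(x)|,\qquad h^*(x)=\sup_y\frac{|h(y)|}{\langle x-y\rangle}.$$
The space $\mathcal X_\eta$ consists of the continuous functions with $\|v\|_\eta=\sup_xe^{-\eta|x|}|v(x)|<\infty$. We write $X\lesssim Y$ for $X\le CY$. Exponents denoted by $C$ are absolute constants.

### 2.2. Noise and tail estimates

Let $B$ be a vector-valued cylindrical Wiener process on $L^2(\mathbb R^2)$, and let $\rho$ be a smooth, radial, compactly supported matrix function. The noise is $W=\rho*B$. Its law is invariant under translations and rotations.

We write $X\prec Y$, or $X=O_\prec(Y)$, if for all $\epsilon',m>0$ and small $\sigma$, with probability at least $1-\sigma^m$, we have $|X|\le\sigma^{-\epsilon'}Y$ for all values of the parameters simultaneously.

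We use two consequences of the Burkholder inequalities. First, a continuous martingale starting at zero with quadratic variation $\prec Y^2$ is $\prec Y$. Second, suppose that $X_j$ is $\mathcal G_{j+1}$-measurable, that $\mathbb E[X_j\mid\mathcal G_{j-L}]=0$, and that $\|X_j\|_{L^m(\Omega)}\lesssim\sigma^{-\epsilon'}y_j$ for all $m,\epsilon'$. Splitting into residue classes modulo $L+1$ gives
$$\sum_jX_j\prec(L+1)\Big(\sum_jy_j^2\Big)^{1/2}. \tag{2.1}$$
In our applications the parameters range over sets of polynomial size in $\sigma^{-1}$, with polynomial Lipschitz constants. Uniformity then follows from a union bound over a net.

## 3. Symmetry and linear stability

### 3.1. The spiral wave

**Assumption 1 (Archimedean spiral).** Equation (1.1) has a bounded solution $U(t,x)=u_*(R_{-\omega t}x)$, where $R_\alpha$ is rotation by $\alpha$ and $\omega\ne0$. Time is scaled so that $U$ has period one. There are $k\neq0$, a nonconstant $1$-periodic solution $\phi$ of $\phi'=k^2D\phi''+f(\phi)$, and a $C^1$ function $S\colon\{|x|\ge1\}\to\mathbb R/\mathbb Z$, such that
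$$|U(t,x)-\phi(t-S(x))|+|\nabla S(x)-ke(x)|\lesssim|x|^{-1}.$$

This rate agrees with the far-field expansion in [19], and allows for the logarithmic term in $S$ found there.

Rotations act on $U$ as time shifts. Its orbit under $\mathrm{SE}(2)$ therefore consists of the solutions
$$U_\gamma(t,x)=U(t+a,x-p),\qquad\gamma=(p,a)\in\mathbb R^2\times\mathbb R.$$
For $|x|\ge2$, the *tangent plane wave* at $x$ is $V_x(t,y)=\phi\big(t-S(x)-ke(x)\cdot(y-x)\big)$. Both $U$ and $V_x$ are bounded entire solutions. Hence Assumption 1 and parabolic regularity give
$$|\partial_{t,y}^{\,j}(U-V_x)(t,y)|\lesssim\langle y-x\rangle^2/|x|\qquad\text{for every }j. \tag{3.1}$$

### 3.2. Linear stability in the far field

A function $e^{i\xi\cdot x}q(t,t-kx_1)$ solves the linearization of (1.1) at $\phi(t-kx_1)$ if $\partial_tq=\mathcal L(\xi)q$, where
$$\mathcal L(\xi)=D\big[(i\xi_1-k\partial_s)^2-\xi_2^2\big]-\partial_s+f'(\phi(s))\quad\text{on }L^2(\mathbb R/\mathbb Z).$$
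It suffices to consider $\xi\in\mathcal B=[-\pi|k|,\pi|k|]\times\mathbb R$. Note that $\mathcal L(0)\phi'=0$.

**Assumption 2 (Stable outgoing wave train).** For $\xi\in\mathcal B$, the spectrum of $\mathcal L(\xi)$ lies in the open left half-plane, except for an algebraically simple eigenvalue $0$ at $\xi=0$. Its continuation satisfies
$$\lambda(\xi)=-ic_g\xi_1-d_\parallel\xi_1^2-d_\perp\xi_2^2+O(|\xi|^3),\qquad c_g,\,d_\parallel,\,d_\perp>0.$$

Let $V(t,y)=\phi(t+\alpha-ke\cdot y)$ be a plane wave with direction $e$, and let $\mathcal S(t,t')$ be the evolution family of the linearization at $V$. Let $O_e$ be the rotation taking $e$ to $e_1$. The next proposition is proved in Appendix A.

**Proposition 3.1.** *There are $\mu>0$, a function $\Psi(z,s)$ which is Schwartz in $z$ and smooth and $1$-periodic in $s$, and a convolution semigroup $K^e_t=K_t^{e_1}\circ O_e$ of real kernels of unit mass, with the following properties. Put*
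$$\Theta v(x)=\int\Psi\big(O_e(x-y),\alpha-ke\cdot y\big)\cdot v(y)\,dy.$$
*Let $t\ge1$ be an integer, let $m>0$, and let $v$ have polynomial growth.*

(a) *We have $\Theta[\partial_tV(0)]=1$ and $\Theta\mathcal S(t,0)v=K_t^e*\Theta v$.*

(b) *With $\vartheta=\Theta\mathcal S(t,0)v$,*
$$|\mathcal S(t,0)v(x)-\vartheta(x)\partial_tV(0,x)|\lesssim\int\frac{|\vartheta(y)-\vartheta(x)|+e^{-\mu t}|v(y)|}{\langle x-y\rangle^{m}}\,dy.$$

(c) *Let $G_t^e$ be the Gaussian density with mean $c_gte$, variance $2d_\parallel t$ along $e$ and variance $2d_\perp t$ across $e$. With $\Gamma_t(z)=t^{-1}\langle(z-c_gte)/\sqrt t\rangle^{-m}$,*
$$|\nabla^jK_t^e|\lesssim t^{-j/2}\Gamma_t,\qquad|K_t^e-G_t^e|\lesssim t^{-1/2}\Gamma_t.$$

(d) *If $c<c_g$ and $\eta>0$ is sufficiently small, the kernel of $\mathcal S$ satisfies*
$$\int|\mathcal S(t,0;x,y)|\,e^{\eta e\cdot(y-x)}\,dy\le C_\eta e^{-c\eta t}.$$

In particular, $\mathcal S(t,t')$ grows at most polynomially in $t-t'$ on spaces with polynomial weights.

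### 3.3. Linear stability of the core

Let $\mathcal M(t,t')$ be the evolution family of the linearization at $U$, and let $\mathcal M=\mathcal M(1,0)$. The *center space* is spanned by $\partial_1U(0)$, $\partial_2U(0)$ and $\partial_tU(0)$. These functions are fixed by $\mathcal M$, and they are independent by (3.1).

**Assumption 3 (Stable core).** For some $\eta_0>0$, every generalized eigenfunction of $\mathcal M$ in $\mathcal X_{\eta_0}$ with an eigenvalue of modulus at least one lies in the (complexified) center space.

The assumption remains true when $\eta_0$ is decreased. In the corotating frame, it says that the extended point spectrum of [19] meets the closed right half-plane only in the simple eigenvalues $0,\pm i\omega$. Assumptions 1–3 are in force from now on.

**Proposition 3.2.** *After decreasing $\eta_0$, there are smooth $1$-periodic solutions $\psi=(\psi_1,\psi_2,\psi_3)$ of the adjoint linearized equation with $(\psi_i,\partial_{\gamma_j}U_\gamma|_{\gamma=0})=\delta_{ij}$. They and their derivatives are $O(e^{-\eta_0|x|})$. For $c<c_g$ and all sufficiently small $\eta>0$,*
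$$\|\mathcal M(t,t')v\|_\eta\lesssim e^{-c\eta(t-t')}\|v\|_\eta\qquad\text{if }(\psi(t'),v)=0. \tag{3.2}$$
*In particular, $\mathcal M(t,t')$ is uniformly bounded on $\mathcal X_\eta$.*

*Proof.* Take $c'>0$ with $c<c'<c_g$, and fix an integer $n$. The kernel of $\mathcal M^n$ has Gaussian bounds. As $|x|\to\infty$ with $y-x$ bounded, we have $|y|-|x|-e(x)\cdot(y-x)\to0$. Thus (3.1), Duhamel's formula and Proposition 3.1(d) give
$$\limsup_{|x|\to\infty}\int|\mathcal M^n(x,y)|\,e^{\eta(|y|-|x|)}\,dy\le C_\eta e^{-c'\eta n}.$$
The product of a compactly supported cutoff with $\mathcal M^n$ is compact on $\mathcal X_\eta$. Letting $n\to\infty$, we see that the essential spectral radius of $\mathcal M$ is at most $e^{-c'\eta}$ for small $\eta$.

Decrease $\eta_0$ so that the essential radius on $\mathcal X_{\eta_0}$ is less than one. By Assumption 3, $\mathcal M^n$ converges on this space to a projection $P$ onto the center space, and $\mathcal M$ has spectral radius $r_0<1$ on $\ker P$. For $\eta<\eta_0$, eigenfunctions in $\mathcal X_\eta$ also belong to $\mathcal X_{\eta_0}$. Hence the spectral radius on $\mathcal X_\eta\cap\ker P$ is at most $\max(r_0,e^{-c'\eta})$, which equals $e^{-c'\eta}$ for small $\eta$.

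The space $\mathcal X_\eta$ lies in the closure of $C_c$ in $\mathcal X_{\eta_0}$. On this closure the coefficients of $P$ are given by measures $\psi_i(0)$ which integrate $e^{\eta_0|x|}$. They are fixed by the adjoint of $\mathcal M$, so they extend to periodic adjoint solutions. Smoothness and decay follow from the Gaussian bounds. Periodicity gives (3.2) for general $t,t'$. ∎

The $\psi_i$ are the *response functions*. We write $\psi_\gamma(t,x)=\psi(t+a,x-p)$, and always take $\eta\le\eta_0/4$.

## 4. Nonlinear stability

### 4.1. The core phase and the local phase

To treat both settings together, we consider the forced equation
$$u(t)=e^{(t-t_0)D\Delta}u(t_0)+\int_{t_0}^te^{(t-t')D\Delta}f(u(t'))\,dt'+\zeta(t). \tag{4.1}$$
The *core phase* $\gamma(t)=(p(t),a(t))$ is the continuous solution of
$$(\psi_{\gamma(t)}(t),v(t))=0,\qquad v(t):=u(t)-U_{\gamma(t)}(t). \tag{4.2}$$
By the implicit function theorem, it exists as long as $\|v(t)\|_\eta$ is small. Here the weight is centered at $p(t)$.

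**Lemma 4.1.** *Let $c,\eta$ be as in Proposition 3.2, and fix $\tau_0>0$. Let $u$ solve (4.1) on $[t_0,t_0+\tau_0]$, with $\|v(t_0)\|_\eta$ and $\|\zeta\|_\infty$ sufficiently small. Put $\tilde v=u-U_{\gamma(t_0)}$ and $\mathcal R=\sup_t\||\tilde v(t)|^2\|_\eta+\|\zeta\|_\infty$. On this interval we have $\|\tilde v\|_\eta\lesssim\|v(t_0)\|_\eta+\|\zeta\|_\infty$ and*
$$|\gamma(t)-\gamma(t_0)|\lesssim\mathcal R,\qquad\|v(t)\|_\eta\le C_0e^{-c\eta(t-t_0)}\|v(t_0)\|_\eta+C\mathcal R,$$
*where $C_0$ does not depend on $\tau_0$.*

*Proof.* By symmetry we may take $\gamma(t_0)=0$. The first bound is Gronwall's inequality. Duhamel's formula gives $\tilde v(t)=\mathcal M(t,t_0)v(t_0)+O(\mathcal R)$ in $\mathcal X_\eta$. The first term is orthogonal to $\psi(t)$, so (4.2) yields $\gamma(t)=O(\mathcal R)$. Now use (3.2) and $\|U_\gamma-U\|_\infty\lesssim|\gamma|$. ∎

Let $\Theta^{x,a}$ be the operator $\Theta$ associated with the plane wave $V_x(\cdot+a,\cdot)$. For a function $u$ on $\mathbb R^2$, consider the scalar equation
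$$\Theta^{x,a}[u-U(a,\cdot)](x)=0 \tag{4.3}$$
for $a$. Suppose that $|u(y)-U(a_0,y)|\le d\langle y-x\rangle^2$. By (3.1) and Proposition 3.1(a), the $a$-derivative of the left side is $-1+O(|x|^{-1}+d+|a-a_0|)$. Fix a large $R_0$. For $|x|\ge R_0$ and small $d$, there is then a unique solution near $a_0$, and for every $m$,
$$|a-a_0|\lesssim\int\langle x-y\rangle^{-m}|u(y)-U(a_0,y)|\,dy. \tag{4.4}$$

**Definition 4.2.** A *local phase* of $u$ is a measurable function $\theta\colon\mathbb R^2\to\mathbb R$ such that $\theta(x)$ solves (4.3) for $|x|\ge R_0$, and $\theta(x)=\theta(R_0e_1)$ for $|x|<R_0$. The *shape error* and the *distortion* are
$$w(x)=u(x)-U(\theta(x),x),\qquad\delta(x)=\operatorname{osc}\theta(x)+|w(x)|.$$

The next lemma gives the recursion for the local phase. It requires the distortion to be small, but not the phase itself.

**Lemma 4.3.** *There is an integer $\tau\ge1$ with the following property. Let $u$ solve (4.1) on $[0,\tau]$, let $\theta$ be a local phase of $u(0)$, and let $\|\delta\|_\infty+\|\zeta\|_\infty$ be sufficiently small. Then $u(\tau)$ has a unique local phase $\theta^+$ close to $\theta$. With $d=\delta^*(x)+\|\zeta\|_\infty$, we have*
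$$|u(t,y)-U(t+\theta(x),y)|\lesssim d\langle y-x\rangle^2,\qquad0\le t\le\tau, \tag{4.5}$$
$$\theta^+(x)=K_\tau^{e(x)}*\theta(x)+\mathcal N(x)+Q(x)+O\big(d^3+d/\langle x\rangle\big), \tag{4.6}$$
$$|w^+(x)|\le\tfrac1{10}\delta^*(x)+C\big[(\operatorname{osc}\theta^+)^*(x)+\|\zeta\|_\infty+d^2+d/\langle x\rangle\big]. \tag{4.7}$$
*Here $\mathcal N=Q=0$ for $|x|<2R_0$. Otherwise, put $V=V_x(\cdot+\theta(x),\cdot)$ and $g=u(0)-U(\theta(x),\cdot)$. Then:*

- *$\mathcal N(x)=\Theta z(x)$, where $z$ is the value at time $\tau$ of the solution of (4.1) linearized at $V$, with zero initial value.*
- *$Q(x)=\mathcal Q_{V,x}(g,\zeta)$ for a quadratic form which is bounded on functions of any given polynomial growth, smooth in the phase and direction of $V$, and covariant under $\mathrm{SE}(2)$. In particular, $|Q(x)|\lesssim d^2$.*

*Proof.* Put $a=\theta(x)$ and $g(t)=u(t)-U(t+a)$. Summing $\delta$ along the segment from $x$ to $y$ gives
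$$|\theta(y)-a|+|g(0,y)|\lesssim\delta^*(x)\langle y-x\rangle^2, \tag{4.8}$$
with a constant independent of $\tau$. Gronwall's inequality gives (4.5). By (4.4), $\theta^+$ exists and $|\theta^+(y)-a|\lesssim d\langle y-x\rangle^2$. For $|x|<2R_0$ this already proves (4.6) and (4.7).

Let $|x|\ge2R_0$. We write $\approx$ for equality up to $O\big((d^3+d/|x|)\langle y-x\rangle^C\big)$. By (3.1) and (4.5), we may replace $U(\cdot+a)$ by $V$ in the equation for $g$. Taylor expansion and Duhamel's formula give
$$g(\tau)\approx\mathcal S(\tau,0)g(0)+z+\tfrac12\int_0^\tau\mathcal S(\tau,t)f''(V)[g_1(t),g_1(t)]\,dt, \tag{4.9}$$
where $g_1$ solves the linearized equation with data $(g(0),\zeta)$.

Next, let $|y-x|\le|x|/2$ and $h=\theta(y)-a$. In equation (4.3) at the point $y$, replace $\Theta^{y,\cdot}$ by $\Theta^{x,\cdot}$, and $U(a+h)-U(a)$ by $V(h)-V(0)$. By (3.1) and (4.8),
$$\Theta^{x,a+h}\big[g(0)-V(h)+V(0)\big](y)\approx0.$$
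We expand in $h$ and use $\Theta[\partial_tV(0)]=1$, where $\Theta=\Theta^{x,a}$. This gives
$$\theta(y)-a\approx\Theta g(0)(y)+\mathcal Q'_{V,y}(g(0)), \tag{4.10}$$
where $\mathcal Q'_{V,y}$ is a quadratic expression in $\Theta g(0)(y)$ and $\partial_a\Theta^{x,a}g(0)(y)$. For $|y-x|>|x|/2$, every term in (4.10) is $\approx0$, so (4.10) holds for all $y$. As $\tau$ is an integer, it also holds with $\theta^+$ and $g(\tau)$ in place of $\theta$ and $g(0)$.

Insert (4.9) and (4.10) into $\theta^+(x)-K^{e(x)}_\tau*\theta(x)$. The terms linear in $g(0)$ cancel by Proposition 3.1(a). The term linear in $\zeta$ is $\mathcal N(x)$, and the quadratic terms define $\mathcal Q$. This proves (4.6).

Finally, let $\vartheta=\Theta\mathcal S(\tau,0)g(0)$. Up to errors $O\big((\|\zeta\|_\infty+d^2+d/|x|)\langle y-x\rangle^C\big)$, we have
$$\vartheta=\theta^+-a,\qquad w^+(x)=\mathcal S(\tau,0)g(0)(x)-\vartheta(x)\partial_tV(0,x).$$
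Proposition 3.1(b) and (4.8) give (4.7) with $Ce^{-\mu\tau}$ in place of $\frac1{10}$, where $C$ is independent of $\tau$. We choose $\tau$ large. ∎

### 4.2. Stability in the deterministic setting

**Theorem 4.4 (Nonlinear stability).** *For every $c\in(0,c_g)$ there are $\eta,\varepsilon,C>0$ such that the following holds. Let $u_0$ be uniformly continuous with $E_0=\|u_0-u_*\|_\infty\le\varepsilon$, and let $u$ solve (1.1) with $u(0)=u_0$. Then*
$$\|u(t)-U(t)\|_\infty\le CE_0,\qquad t\ge0. \tag{4.11}$$
*There is $\gamma\in\mathbb R^3$ with $|\gamma|\le CE_0$ such that*
$$|u(t,x)-U_\gamma(t,x)|\le CE_0\,e^{-\eta(ct-|x|)}. \tag{4.12}$$
*Moreover, there is a function $\theta$ with $|\theta|\le CE_0$ such that, for all $t\ge0$ and $x\in\mathbb R^2$,*
$$|u(t,x)-U_\gamma(t+\theta(t,x),x)|+|\nabla\theta(t,x)|\le CE_0(1+t)^{-1/2}. \tag{4.13}$$

The proof is given in Section 6.1. Applying (4.11) to $u_0=u_*+hv$ and letting $h\to0$, we also obtain
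$$\|\mathcal M(t,t')v\|_\infty\lesssim\|v\|_\infty,\qquad t\ge t'. \tag{4.14}$$

*Remark 4.5.* The proof uses the periodicity of $U$, but not that it rotates rigidly. It therefore applies equally to target patterns which satisfy the remaining assumptions.

### 4.3. Stochastic perturbations

We now consider
$$du=[D\Delta u+f(u)]\,dt+\sigma\,dW,\qquad u(0)=u_*. \tag{4.15}$$
Since $f$ is Lipschitz, this equation has a unique global mild solution in every $\mathcal X_\eta$ with $\eta>0$. The noise is unbounded in space, so estimates can only be uniform on a bounded region. We use the disc of radius $\sigma^{-5}$, which is far larger than the distance the waves travel up to time
$$T_\sigma=\sigma^{-2}|\log\sigma|.$$

**Theorem 4.6 (Stochastic stability).** *There are $\kappa>0$, constants $\nu_\sigma$, and continuous adapted processes $\gamma=(p,a)$ with the following property. Let $\epsilon,m>0$, and let $\sigma$ be sufficiently small. With probability at least $1-\sigma^m$, for all $t\le T_\sigma$ and $|x|\le\sigma^{-5}$,*
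$$|u(t,x)-U_{\gamma(t)}(t,x)|\le\sigma^{1-\epsilon}\langle x-p(t)\rangle, \tag{4.16}$$
$$\inf_{\theta\in\mathbb R}\ \sup_{|y-x|\le1}|u(t,y)-U(\theta,y-p(t))|\le\sigma^{1-\epsilon}. \tag{4.17}$$
*On the same event, with the retarded time $t'=\max(t-|x|/c_g,0)$,*
$$\big|u(t,x)-U_{\gamma(t')}\big(t+\nu_\sigma(t-t'),x\big)\big|\le\sigma^\kappa. \tag{4.18}$$

Thus no new defects form. An observer at $x$ sees the spiral as it was when the waves reaching $x$ left the core, corrected by a frequency shift acquired on the way.

**Theorem 4.7 (Brownian motion of the core).** *As $\sigma\to0$, the process $\gamma(\sigma^{-2}t)$ converges in law, locally uniformly in $t\ge0$, to*
$$\big(\sqrt{\Sigma_1}\,\beta_1(t),\ \sqrt{\Sigma_1}\,\beta_2(t),\ \bar bt+\sqrt{\Sigma_3}\,\beta_3(t)\big),\qquad\Sigma_i=\int_0^1\|\rho^\top*\psi_i(t)\|_{L^2}^2\,dt.$$
*Here $\beta_1,\beta_2,\beta_3$ are independent standard Brownian motions and $\bar b$ is a constant.*

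The proofs are given in Sections 6.2–6.4.

## 5. Examples

### 5.1. Oscillatory media

Consider $\partial_tA=\Delta A+A-(1+i\beta)|A|^2A$, whose spirals are studied in [9, 13]. The plane wave with wavenumber $q$ has amplitude $r=\sqrt{1-q^2}$ and linear dispersion relation
$$\lambda_\pm(\xi)=-|\xi|^2-r^2\pm\sqrt{r^4+4q^2\xi_1^2+4i\beta qr^2\xi_1}.$$
Before rescaling time, this gives $c_g=-2\beta q$, $d_\perp=1$ and $d_\parallel=1-2(1+\beta^2)q^2/r^2$. For $\xi_1\ne0$, we have $\operatorname{Re}\lambda_+(\xi_1,0)<0$ exactly when
$$4\beta^2q^2r^4<(\xi_1^2+r^2)^2(\xi_1^2+2r^2-4q^2),$$
and this follows from $d_\parallel>0$. Hence Assumption 2 holds if $\beta q<0$ and $d_\parallel>0$.

### 5.2. Excitable media

Our results use no gauge symmetry, so they also concern excitable systems of FitzHugh–Nagumo type in which all components diffuse. Spectra of spirals in such media are computed in [2, 19, 24]. The computations support Assumption 3 away from instabilities such as meandering, where a further pair of eigenvalues crosses the imaginary axis. We do not verify Assumption 3 analytically for a particular equation.

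## 6. Proof of nonlinear stability

We first record how the direction in (4.6) can be frozen. Put $\mathsf c=c_g\tau$. Given a step $n$ and a point $x$, write
$$r=|x|,\qquad e=e(x),\qquad x_j=x-\mathsf c(n-j)e,\qquad K_i=K^e_{i\tau},\qquad G_i=G^e_{i\tau},$$
where $K_0$ is the Dirac mass. We will look back $\ell$ steps, always with $\mathsf c\ell\le r/4$. For $n-\ell\le j\le n$ and all $y$,
$$|e(y)-e|+\langle y\rangle^{-1}\lesssim\langle y-x_j\rangle/r. \tag{6.1}$$
The kernel $K^{e(y)}_\tau-K^e_\tau$ has mean zero. Replacing $e(y)$ by $e$ in (4.6) at the point $y$ therefore costs $O(\|\delta\|_\infty\langle y-x_j\rangle/r)$.

Suppose that $|h_j(y)|\le h\langle y-x_j\rangle/r+h'$. By Proposition 3.1(c), the sum $I=\sum_{i<\ell}K_i*h_{n-1-i}$ satisfies
$$|I(x)|\lesssim h\frac{\ell^{3/2}}r+h'\ell,\qquad\operatorname{osc}I(y)\lesssim h\frac{\ell+\sqrt\ell\,|y-x|}r+h'\sqrt\ell. \tag{6.2}$$
Since $K_\ell$ and $G_\ell$ both have unit mass, the same proposition gives
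$$\|K_\ell*\theta-G_\ell*\theta\|_\infty\lesssim\|\operatorname{osc}\theta\|_\infty. \tag{6.3}$$

### 6.1. Deterministic stability

Let $M=A_0E_0$ be small, where $A_0\ge2$ will be chosen at the end. Suppose that $\|u(t)-U(t)\|_\infty\le M$ on $[0,t_*]$. The constants below do not depend on $A_0$, $M$ or $t_*$.

Apply Lemma 4.1 with a speed $c'\in(c,c_g)$, and with $\tau_0$ so large that $C_0e^{-c'\eta\tau_0}\le\frac12e^{-c\eta\tau_0}$. Initially $|\gamma(0)|+\|v(0)\|_\eta\lesssim E_0$, and on each interval $\mathcal R\lesssim(M+|\gamma(t_0)|)\|v(t_0)\|_\eta$. By induction,
$$\|v(t)\|_\eta+|\gamma(t)-\gamma(t_*)|\lesssim E_0e^{-c\eta t},\qquad t\le t_*. \tag{6.4}$$

Translate the plane so that $p(t_*)=0$. For $n\tau\le t_*$, let $a(t_*)+\theta_n$ be the local phase of $u(n\tau)$ close to $a(t_*)$. Denote its shape error and distortion by $w_n$ and $\delta_n$. By (4.4) and (6.4), with $c_1=c\tau/2$,
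$$|\theta_n|+\delta_n\lesssim M\ \text{ on }\mathbb R^2,\qquad|\theta_n(x)|+\delta_n(x)\lesssim M/n\ \text{ for }|x|\le c_1n. \tag{6.5}$$
For $r=|x|\ge c_1n$, the frozen form of (4.6) is
$$\theta_{j+1}(y)=K_1*\theta_j(y)+O\big(\delta_j^*(y)^2+\|\delta_j\|_\infty\langle y-x_j\rangle/r\big). \tag{6.6}$$

**Lemma 6.1.** *We have $\|\delta_n\|_\infty\lesssim Mn^{-1/2}$.*

*Proof.* We show by induction that $\|\delta_n\|_\infty\le AMn^{-1/2}$. For $n\le n_0$ this follows from (6.5), provided that $A\ge C\sqrt{n_0}$.

Let $n>n_0$ and $\ell=\lceil\alpha n\rceil$, with $\alpha$ small. In the preceding $\ell$ steps the distortion is at most $\bar\delta=2AMn^{-1/2}$. For $|x|\ge c_1n$, we iterate (6.6) and apply (6.2) to get
$$\operatorname{osc}\theta_n(x)\lesssim M\ell^{-1/2}+\bar\delta\,\ell/n+\bar\delta^2\sqrt\ell.$$
By (6.5), this bound holds for all $x$. Using (4.7) for $|x|\ge c_1n$ and (6.5) elsewhere, we obtain
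$$\|\delta_n\|_\infty\le CM(\alpha n)^{-1/2}+\big(\tfrac1{10}+C\alpha+CAM+Cn^{-1}\big)\bar\delta.$$
The induction closes if we choose $\alpha$ small, then $n_0$ and $A$ large, and finally $M$ small. ∎

The next lemma is the approximate maximum principle.

**Lemma 6.2.** *For large $n$ and $\ell=\lceil n^{2/3}\rceil$,*
$$\|\theta_n\|_\infty\le\|\theta_{n-\ell}\|_\infty+CMn^{-1/2}.$$

*Proof.* We bound $\theta_n(x)$ from above; the lower bound is obtained in the same way. By (6.5) we may assume $|x|\ge c_1n$. Put $\bar\delta=Mn^{-1/2}$ and $\Lambda_j(y)=\langle(y-x_j)/\sqrt\ell\rangle$.

*Step 1: the phase is nearly affine.* Let $\ell_1=\lceil n^{5/6}\rceil$, $j_0=n-2\ell$ and $\vartheta_j=K_{j-n+\ell_1}*\theta_{n-\ell_1}$. For $j_0\le j\le n$, Lemma 6.1, (6.6) and (6.2) give
$$\operatorname{osc}(\theta_j-\vartheta_j)(y)\lesssim\bar\delta\,\frac{\ell_1+\sqrt{\ell_1}\,|y-x_j|}n+\bar\delta^2\sqrt{\ell_1}\lesssim\bar\delta n^{-1/12}\Lambda_j(y).$$
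Moreover, $\|\nabla\vartheta_{j_0}\|_\infty\lesssim\bar\delta$ and $\|\nabla^2\vartheta_{j_0}\|_\infty\lesssim\bar\delta\ell_1^{-1/2}$. Put $q=\nabla\vartheta_{j_0}(x_{j_0})$. Since $\nabla\vartheta_j=K_{j-j_0}*\nabla\vartheta_{j_0}$, we have $|\nabla\vartheta_j-q|\lesssim\bar\delta(\ell/\ell_1)^{1/2}\Lambda_j$. Therefore
$$\operatorname{osc}(\theta_j-q\cdot y)\lesssim\bar\delta n^{-1/12}\Lambda_j,\qquad j_0\le j\le n. \tag{6.7}$$

*Step 2: the slope controls the distortion.* Put $b=|q|+\bar\delta n^{-1/12}$ and $Y_j=\sup_y|w_j(y)|/(b\Lambda_j(y))$. We have $\Lambda_j^*=\Lambda_j$, and $\Lambda_j\le2\Lambda_{j+1}$ for large $n$. Hence (4.7), (6.1) and (6.7) give $Y_{j+1}\le Y_j/5+C$. Since $Y_{j_0}\lesssim n^{1/12}$, we conclude that $\delta_j^*\lesssim b\Lambda_j$ for $n-\ell\le j\le n$.

Now iterate (6.6) over $\ell$ steps. The quadratic terms contribute $O(\ell b^2)$, and the other errors are bounded by (6.2). We replace $K_\ell$ by $G_\ell$ using (6.3). As $\ell^{3/2}\lesssim n$ and $\ell\bar\delta^2n^{-1/6}\lesssim\bar\delta$, the result is
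$$\theta_n(x)\le G_\ell*\theta_{n-\ell}(x)+C\ell|q|^2+C\bar\delta. \tag{6.8}$$

*Step 3: the dichotomy.* Let $C_1$ be a large constant. If $|q|\le C_1\bar\delta n^{-1/12}$, then $\ell|q|^2\lesssim\bar\delta$, and (6.8) proves the claim.

Otherwise, let $|y-x_{n-\ell}|\le\sqrt\ell$, and compare $y$ with $y+\sqrt\ell\,q/|q|$. By (6.7),
$$\theta_{n-\ell}(y)\le\sup\theta_{n-\ell}-\tfrac12\sqrt\ell\,|q|.$$
These points carry a fixed positive fraction of the mass of the probability density $G_\ell(x-\cdot)$. Thus $G_\ell*\theta_{n-\ell}(x)\le\sup\theta_{n-\ell}-C^{-1}\sqrt\ell\,|q|$. This gain absorbs the term $C\ell|q|^2$ in (6.8), because $\sqrt\ell\,|q|\lesssim Mn^{-1/6}$. ∎

*Proof of Theorem 4.4.* Iterate Lemma 6.2 until the index falls below a large number $n_1$. The errors add up to at most $CM\sum_{j\ge n_1/2}j^{-7/6}\lesssim Mn_1^{-1/6}$. Before step $n_1$ we use Gronwall's inequality. Together with Lemma 6.1 and (6.4), this gives
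$$\|u(t)-U(t)\|_\infty\le C(n_1)E_0+CMn_1^{-1/6},\qquad t\le t_*.$$
Choose $n_1$, and then $A_0$, so that the right side is at most $M/2$. For small $E_0$, continuity now allows $t_*$ to be arbitrary, which proves (4.11).

By (6.4), $\gamma(t)$ has a limit $\gamma$, and (4.12) holds. Lemma 6.1 applies with this limit in place of $\gamma(t_*)$. Estimate (4.13) then follows from (4.5), if we take for $\theta(t,\cdot)$ a mollification of $\theta_{\lfloor t/\tau\rfloor}$ at unit scale. ∎

### 6.2. Stochastic stability, the core

Let $\chi_\sigma(x)=\chi_1(\sigma^{10}x)$, where $\chi_1\in C_c^\infty$ equals one on the unit disc. We replace $W$ by $\chi_\sigma W$. By Gronwall's inequality in $\mathcal X_1$, this changes the solution by $O_\prec(\exp(-\sigma^{-9}))$ for $t\le T_\sigma$ and $|x|\le2\sigma^{-5}$. It therefore suffices to study the modified equation. We let $\gamma$ be its core phase, stopped if $\|v\|_\eta$ reaches a small fixed constant.

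On $[n\tau,(n+1)\tau]$, the solution satisfies (4.1) with a Gaussian forcing $\zeta_n$. These forcings are independent, and $\|\zeta_n\|_\infty\prec\sigma$ for $n\le N:=\lceil T_\sigma/\tau\rceil$. For negative times we set $u=U$ and switch off the noise.

Write $(p_n,a_n)=\gamma(n\tau)$. Let $\theta_n$ be the local phase of $u(n\tau)$ relative to the spiral centered at $p_n$. It is defined by translating Definition 4.2, starting from $\theta_0=0$ and choosing $\theta_{n+1}$ close to $\theta_n$. Fix a small $\kappa>0$ and any $\epsilon\in(0,\kappa/4]$, and put
$$s=\sigma^{1-\epsilon},\qquad\hat s=\sigma^{1+\kappa},\qquad L=\lceil\sigma^{-4\kappa}\rceil,\qquad r_1=\sigma^{-\epsilon/2},\qquad r_2=\sigma^{-3/2}.$$
We take $\kappa\le1/100$ so small that all quantities $s^2L^C$ below are at most $\sigma^{19/10}$.

Let $n_*$ be the first step at which the phases are undefined or one of the following bounds fails, with $n_*=N$ if this does not happen earlier:
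$$\|v(n\tau)\|_\eta+|\theta_n(p_n)-a_n|+\|\delta_n\|_\infty\le s, \tag{6.9}$$
$$|\theta_n(y)-\theta_n(x)|\le\hat s\sqrt L\qquad\text{for }|x|\ge\sigma^{-1},\ |y-x|\le\sqrt L. \tag{6.10}$$
The second bound says that the average slope in the far field is much smaller than $\sigma$.

By Lemmas 4.1 and 4.3, outside a negligible event the phases still exist at step $n_*$, and (6.9) holds there with $Cs$ in place of $s$. All estimates below refer to $n\le n_*$, and martingales are stopped accordingly.

**Lemma 6.3.** *We have*
$$\|v(t)\|_\eta\prec\sigma,\qquad|\gamma(t)-\gamma(t')|\prec\sigma\langle t-t'\rangle^{1/2}, \tag{6.11}$$
$$|\theta_n(x)-a_n|+\delta_n(x)\prec\sigma r_1\qquad\text{for }|x|\le2r_1. \tag{6.12}$$
*In particular, $|p(t)|\prec1$.*

*Proof.* Use Lemma 4.1 with $\tau_0$ a large multiple of $\tau$. By (6.9), we have $|\tilde v(x)|\lesssim s\langle x-p\rangle$. Splitting at $|x-p|=\sigma^{-1/2}$ gives $\mathcal R\lesssim\sigma^{1/4}\|v(t_0)\|_\eta+O_\prec(\sigma)$. Iteration proves the first bound.

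For fixed $\gamma$, the adjoint equation shows that
$$d(\psi_\gamma,u-U_\gamma)=\big(\psi_\gamma,f(u)-f(U_\gamma)-f'(U_\gamma)(u-U_\gamma)\big)\,dt+\sigma(\psi_\gamma,\chi_\sigma dW).$$
At $\gamma(t)$, the $\gamma$-derivative of $(\psi_\gamma,u-U_\gamma)$ is $-I+O_\prec(\sigma)$. The Itô–Wentzell formula applied to (4.2) therefore gives
$$d\gamma=\sigma\big(I+O_\prec(\sigma)\big)(\psi_\gamma,\chi_\sigma dW)+\Big[\tfrac12\big(\psi_\gamma,f''(U_\gamma)[v,v]\big)+\sigma^2b_0(t+a)+O_\prec(\sigma^3)\Big]dt. \tag{6.13}$$
The smooth periodic function $b_0$ collects the Itô corrections at $v=0$. The cutoff has an exponentially small effect here, since $|p|\lesssim sN$. As $\sigma^2N\prec1$, the second bound in (6.11) follows.

For (6.12), apply Duhamel's formula around $U_{\gamma(t_0)}$ on $[t_0,n\tau]$, where $n\tau-t_0$ is a large multiple of $r_1$. On the disc $|x|\le3r_1$ we have the following contributions:

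- The initial value contributes $O_\prec(\sigma)$, by (3.2).
- The noise contributes $O_\prec(\sigma r_1)$, by (4.14).
- The quadratic terms from $|x|\le6r_1$ contribute $O_\prec(s^2r_1^3)$, by (6.9) and (4.14).
- The remaining quadratic terms are exponentially small, since $\mathcal M(t,t')$ is bounded on $\mathcal X_\eta$.

Thus $u(n\tau)-U(a_n,\cdot-p_n)\prec\sigma r_1$ on this disc, and (4.4) gives (6.12). ∎

### 6.3. Stochastic stability, the far field

To pass from $\theta_j$ to $\theta_{j+1}$, we apply Lemma 4.3 with center $p_j$ and then move the center to $p_{j+1}$. By (3.1), $\nabla U+ke\,\partial_tU=O(\langle x\rangle^{-1})$, and by Assumption 1, $\nabla S-ke=O(\langle x\rangle^{-1})$. Moving the center by $h$ and the phase by $-ke(y)\cdot h$ thus changes the left side of (4.3) at $y$ by $O_\prec(|h|/\langle y\rangle)$. We obtain
$$\theta_{j+1}(y)+ke(y)\cdot(p_{j+1}-p_j)=K_\tau^{e(y)}*\theta_j(y)+\mathcal N_j(y)+F_j(y)+O_\prec(s/\langle y\rangle),$$
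where $F_j=Q_j+O(s^3)=O(s^2)$.

The term $\mathcal N_j(y)$ is a stochastic integral against $dB(t,y')$ over one step. Its integrand is adapted and bounded by $C\sigma\langle y-y'\rangle^{-3}$. By Young's inequality, $\sum_{1\le i<\ell}K_i*\mathcal N_{n-1-i}$ has quadratic variation at most
$$C\sigma^2\sum_{1\le i<\ell}\|K_i\|_{L^2}^2\lesssim\sigma^2\log\ell.$$
This sum is therefore $\prec\sigma$, as is the term with $i=0$. Freezing the direction and iterating, we find
$$\theta_n(y)+ke\cdot(p_n-p_{n-\ell})=K_\ell*\theta_{n-\ell}(y)+I(y)+J(y)+O_\prec(\sigma), \tag{6.14}$$
where $J=\sum_{i<\ell}K_i*F_{n-1-i}$. By (6.2), for $|y-x|\le\sqrt\ell$,
$$I(x)\prec s\ell^{3/2}/r,\qquad\operatorname{osc}I(y)\prec s\ell/r. \tag{6.15}$$
The bound $F_j=O(s^2)$ does not suffice for $N$ steps. The following lemma improves it.

**Lemma 6.4.** *There is a constant $\bar\nu=O(\sigma^{19/10})$ with the following property. Put $\nu=\bar\nu\chi_\sigma^2$, and let $\varpi=\sigma^{19/10}$ if $r<r_2$ and $\varpi=\hat s^2$ if $r\ge r_2$. Suppose that $\ell\le N$, and that $\ell\ge\sigma^{-1}$ if $r\ge r_2$. Then, for $n\ge0$ and $|y-x|\le\sqrt\ell$,*
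$$J(x)-\nu(x)\min(\ell,n)\prec\varpi\ell,\qquad\operatorname{osc}J(y)\prec\varpi\sqrt\ell.$$

*Proof.* For $r<r_2$ this is (6.2), so let $r\ge r_2$. Up to negligible tails, only points $|y|\ge r_2/2$ contribute to $J$. The steps $0\le j<L$ and the term $i=0$ contribute $O(L\sigma^{19/10})$, which is admissible.

*Step 1: separating old and new noise.* Fix such a point $y$, and a step $j$ with $L\le j<n_*$. Let $U^\circ$ be the spiral with center $p_{j-L}$ and time shift $\theta_{j-L}(y)$. Let $V$ be the plane wave with direction $e(y)$ whose phase at $y$ is
$$\alpha(y)=\theta_{j-L}(y)-S(y-p_{j-L}).$$
Then $U^\circ-V\prec\sigma^{3/2}\langle\cdot-y\rangle^2$. By (6.9) and Lemma 4.3, $u-U^\circ\prec sL\langle\cdot-y\rangle$ during the $L$ steps before step $j$. Duhamel's formula gives
$$(u-U^\circ)(j\tau)=\mathcal S(L\tau,0)g^\circ+z+O_\prec\big(s^2L^C\langle\cdot-y\rangle^C\big).$$
Here $g^\circ$ is the difference at step $j-L$, and $z$ is the linear response around $V$ to $\zeta_{j-L},\dots,\zeta_{j-1}$.

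The function $g$ which enters $Q_j(y)$ differs from $(u-U^\circ)(j\tau)$ by a multiple of $\partial_tV(0)$, up to an error of the same size. The multiple is fixed by (4.3). With $\Pi h=h-\Theta h(y)\,\partial_tV(0)$, we get
$$g=\Pi\mathcal S(L\tau,0)g^\circ+\Pi z+O_\prec\big(s^2L^C\langle\cdot-y\rangle^C\big).$$
By (4.10), $\Theta g^\circ$ agrees with $\theta_{j-L}-\theta_{j-L}(y)$ up to such an error. By (6.10), the gradient of $K^{e(y)}_{L\tau}*\theta_{j-L}$ is $O(\hat s\langle\cdot-y\rangle)$. Proposition 3.1(a) and (b) now yield
$$\Pi\mathcal S(L\tau,0)g^\circ\prec\hat s\langle\cdot-y\rangle^C.$$

*Step 2: the conditional mean.* Replacing the plane wave in $Q_j(y)$ by $V$ costs $O_\prec(s^3L)$. Given the past at step $j-L$, the objects $V$ and $g^\circ$ are known, and $(\Pi z,\zeta_j)$ is centered Gaussian. The cross term in the quadratic form thus has conditional mean zero. Hence
$$F_j(y)=\chi_\sigma(y)^2\,\nu_0(\alpha(y))+X_j(y)+O_\prec(\hat s^2).$$
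Here $X_j$ has conditional mean zero and size $s^2L^C$ in the sense of (2.1). The number $\nu_0(\alpha)$ is the mean of $\mathcal Q_{V,y}(\Pi z,\zeta_j)$ for the noise without cutoff.

Since the noise is homogeneous and isotropic, $\nu_0$ depends only on $\alpha$. It is $1$-periodic, with Lipschitz norm $O(\sigma^2L^C)$. We define $\bar\nu=\int_0^1\nu_0$.

By (2.1), the $X_j$ contribute $O_\prec(\sigma^{19/10}\sqrt\ell)$ to $J$ and $O_\prec(\sigma^{19/10})$ to its oscillation. Both are admissible, since $\ell\ge\sigma^{-1}$.

*Step 3: averaging over a wavelength.* Let $h=\nu_0(\alpha(\cdot))-\bar\nu$. Up to negligible tails we have $|e(y)-e|\prec r^{-1/2}$. Therefore
$$\alpha(y+te)=\alpha(y)-kt+O(\sigma^{1/2}),\qquad0\le t\le1/|k|.$$
The average of $h(y+te)$ over these $t$ is thus $O(\sigma^{19/10+1/2})$. Moving the translation onto the kernel gives
$$|K_i*h|+\sqrt i\,|\nabla K_i*h|\prec\sigma^{19/10}\big(i^{-1/2}+\sigma^{1/2}\big).$$
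After summation over $i$, these errors are admissible too. The variation of $\chi_\sigma$ over distances $O(N)$ is negligible, and the lemma follows. ∎

*Proof of Theorem 4.6.* *Step 1: comparison with the retarded core phase.* Put $n'=n-\lfloor|x|/\mathsf c\rfloor$, and define
$$\bar\theta_n(x)=a_{n'}+ke(x)\cdot(p_{n'}-p_n)+\nu(x)(n_+-n'_+),\qquad\mathcal E_n=\theta_n-\bar\theta_n.$$
Then $\mathcal E_n=0$ for $n\le0$, and $\mathcal E_n(x)\prec s$ for $|x|\le r_1$ by Lemma 6.3.

Let $r\ge r_1$. The retarded indices of $(n,x)$ and $(n-\ell,y)$ differ by $O(\langle y-x_{n-\ell}\rangle)$. Hence (6.11) and (6.1) give, for $|y-x_{n-\ell}|\prec\sqrt\ell$,
$$\bar\theta_{n-\ell}(y)-ke\cdot(p_n-p_{n-\ell})+\nu(x)\min(\ell,n)=\bar\theta_n(x)+O_\prec(\sigma\ell^{1/4}). \tag{6.16}$$
Other values of $y$ can be ignored in convolutions with $K_\ell$ and $G_\ell$, because all functions involved are polynomially bounded in $\sigma^{-1}$.

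Let $\bar r=\min(r,N)$ and $\ell=\lceil\bar r^{4/5}\rceil$. Combining (6.14)–(6.16), (6.3) and Lemma 6.4 gives
$$\mathcal E_n(x)=G_\ell*\mathcal E_{n-\ell}(x)+O_\prec\big(s\bar r^{1/5}+\varpi\ell\big).$$
Up to a negligible tail, $G_\ell(x-\cdot)$ is a probability density on the annulus $r-2\mathsf c\ell\le|y|\le r-\mathsf c\ell/2$. We iterate until we reach time zero or the disc of radius $r_1$.

For $R\le N$, there are $O(R^{1/5})$ iterations with radius in $[R,2R]$, covering $O(R)$ steps. There are $O(N^{1/5})$ iterations with radius above $N$, covering $O(N)$ steps. Adding the errors, we obtain
$$\mathcal E_n(x)\prec s\bar r^{2/5}+\sigma^{19/10}\min(\bar r,r_2)+\hat s^2\bar r. \tag{6.17}$$

*Step 2: closing the bootstrap.* We use (6.14) again, now with
$$\ell=\big\lceil\max(\bar r^{9/10},\sigma^{3\kappa/2}\bar r)\big\rceil.$$
By (6.16), the function $\theta_{n-\ell}-\mathcal E_{n-\ell}$ is constant up to $O_\prec(\sigma\ell^{1/4})$ on the relevant region. Let $\bar{\mathcal E}$ denote the right side of (6.17). For $|y-x|\le\sqrt\ell$, we obtain
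$$\theta_n(y)-\theta_n(x)\prec\sigma+\langle y-x\rangle\Big[\ell^{-1/2}\bar{\mathcal E}+\sigma\ell^{-1/4}+s\ell/r+\varpi\sqrt\ell\Big].$$
Since $\bar r\prec\sigma^{-2}$, the three parts of $\ell^{-1/2}\bar{\mathcal E}$ are $\prec s\bar r^{-1/20}$, $\sigma^{23/20-3\kappa/4}$ and $\sigma^{1+5\kappa/4}$, respectively. Also $s\ell/r\lesssim s\bar r^{-1/10}+\sigma^{1+5\kappa/4}$, and the two other terms are smaller than these. Thus, for $r\ge r_1$,
$$\theta_n(y)-\theta_n(x)\prec\sigma+\langle y-x\rangle\big(s\bar r^{-1/20}+\sigma^{1+5\kappa/4}\big).$$

This improves (6.10) by a positive power of $\sigma$. Together with (6.12), it also gives $\|\operatorname{osc}\theta_n\|_\infty\prec\sigma^{\epsilon/40}s$. For $|x|\ge r_1$, estimate (4.7) then yields $|w_n(x)|\le s/10+O_\prec(\sigma^{\epsilon/40}s)$; moving the center adds only $O_\prec(\sigma+s/r_1)$. The remaining parts of (6.9) are improved by Lemma 6.3. Hence, outside an event of probability smaller than any power of $\sigma$, the bounds (6.9) and (6.10) hold for all $n\le N$.

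*Step 3: conclusion.* Since $\epsilon$ can be arbitrarily small, (6.9), (6.11) and Gronwall's inequality over one step give (4.16) and (4.17).

By (6.17), $\mathcal E_n\prec\sigma^{2\kappa}$. Move the center from $p_n$ to $p_{n'}$ and subtract $ke(x)\cdot(p_{n'}-p_n)$ from the phase. This changes the value of the spiral at $x$ by $O_\prec(|p_n-p_{n'}|/\langle x\rangle)=O_\prec(\sigma)$. We obtain (4.18) with $\nu_\sigma=\bar\nu/\tau$. ∎

### 6.4. Brownian motion of the core

With the far field under control, it remains to average (6.13). Reductions of this type for patterns with a spectral gap can be found in [10, 12].

*Proof of Theorem 4.7.* Put $t_1=|\log\sigma|^2$ and $\gamma^\circ=\gamma(t-t_1)$. On $[t-t_1,t]$ we have $\|u-U_{\gamma^\circ}\|_\eta\prec\sigma$. We apply Duhamel's formula around $U_{\gamma^\circ}$ in $\mathcal X_{2\eta}$, and project out the center space. The initial value is negligible by (3.2). For $t\ge t_1$ this gives
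$$v(t)=\sigma z(t)+O_\prec(\sigma^2)\ \text{ in }\mathcal X_{2\eta},\qquad z(t)=(I-P_{\gamma^\circ}(t))\int_{t-t_1}^t\mathcal M_{\gamma^\circ}(t,t')\,dW(t').$$
Here $\mathcal M_\gamma$ and $P_\gamma$ are the linear evolution and the center projection at $U_\gamma$.

Substitute $\sigma z$ for $v$ and $\gamma^\circ$ for $\gamma$ in the drift of (6.13). The error is $O_\prec(\sigma^3)$. Given the past at time $t-t_1$, the resulting expression has conditional mean $\sigma^2b(t+a(t-t_1))$. The function $b$ is $1$-periodic and does not depend on $p$. By (3.2), it converges uniformly to a continuous function as $t_1\to\infty$. By (2.1), the fluctuation around the conditional mean integrates to $O_\prec(\sigma)$ up to time $T_\sigma$.

Over one period, $a$ changes by $O_\prec(\sigma)$. On the timescale $\sigma^{-2}$, the drift of $\gamma$ therefore converges in probability to $t\int_0^1b$, where $b$ now denotes the limit. In the same way, the quadratic covariation of the martingale part converges to $t\Sigma$, with
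$$\Sigma_{ij}=\int_0^1\big(\rho^\top*\psi_i(t),\rho^\top*\psi_j(t)\big)\,dt.$$
The martingale central limit theorem gives convergence to a Brownian motion with this drift and covariance.

Finally, a rotation of the plane preserves the law of the noise, rotates $p$, and shifts the spiral in time. Averages over a period are unchanged by time shifts. Hence $\int_0^1b$ and $\Sigma$ are invariant under all rotations of the $p$-variable. This forces $\int_0^1b=(0,0,\bar b)$ and $\Sigma=\operatorname{diag}(\Sigma_1,\Sigma_1,\Sigma_3)$. ∎

## Appendix A. Estimates for wave trains

*Proof of Proposition 3.1.* By symmetry, take $e=e_1$ and $\alpha=0$. Write $e^{t\mathcal L(\xi)}(s,s')$ for the integral kernel on $\mathbb R/\mathbb Z$. The Bloch representation is
$$\mathcal S(t,0;x,y)=(2\pi)^{-2}\int_{\mathcal B}e^{i\xi\cdot(x-y)}\,e^{t\mathcal L(\xi)}(t-kx_1,-ky_1)\,d\xi. \tag{A.1}$$
The integrand is analytic in $\xi$ and periodic in $\xi_1$.

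For small $\xi$, let $q_\xi$ and $\tilde q_\xi$ be analytic right and left eigenfunctions for $\lambda(\xi)$. We normalize them so that $q_0=\phi'$, $q_{-\xi}=\overline{q_\xi}$ and $\int_0^1\tilde q_\xi\cdot q_\xi=1$. Take even cutoffs $\chi,\tilde\chi$ with small support, such that $\chi=1$ near zero and $\tilde\chi=1$ on $\operatorname{supp}\chi$. Let $\lambda_2$ be the quadratic Taylor polynomial of $\lambda$. Define $\Psi(\cdot,s)$, $\Xi(\cdot,s)$ and $K_t^{e_1}$ as the inverse Fourier transforms of
$$\chi(\xi)\tilde q_\xi(s),\qquad\tilde\chi(\xi)q_\xi(s),\qquad\exp\big(t\lambda_2+t\tilde\chi(\lambda-\lambda_2)\big).$$

The function $e^{-t\lambda(\xi)-i\xi\cdot y}\tilde q_\xi(t-ky_1)$ solves the adjoint linearized equation. This gives the second identity in (a). The first follows by expanding in a Fourier series in $s$, since only the zero mode meets the support of $\chi$.

For (c), remove the drift, rescale $\xi$ by $t^{-1/2}$, and integrate by parts. The rescaled symbol and its derivatives have uniform Gaussian bounds, and the cubic remainder supplies the factor $t^{-1/2}$.

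For (b), split $e^{t\mathcal L(\xi)}$ into $\chi e^{t\lambda}q_\xi\otimes\tilde q_\xi$ and a remainder. The first part contributes
$$\int\Xi(x-y,-kx_1)\vartheta(y)\,dy$$
to $\mathcal S(t,0)v(x)$, and $\int\Xi(z,s)\,dz=\phi'(s)$. For $t\ge1$, the kernel of the remainder and its $\xi$-derivatives are $O(e^{-\mu t(1+\xi_2^2)})$. For bounded $\xi$, this follows from Assumption 2, compactness and analytic semigroup theory. For large $\xi_2$, it follows from the energy estimate. Parabolic smoothing gives the pointwise bound, and Cauchy's formula gives the derivatives. Integrating by parts in (A.1) produces a kernel of size $e^{-\mu t}\langle x-y\rangle^{-m}$, which proves (b).

For (d), shift $\xi$ to $\xi-i\eta e_1$ in (A.1). This extracts the factor $e^{\eta(x_1-y_1)}$. For small real $\xi$,
$$\operatorname{Re}\lambda(\xi-i\eta e_1)\le-C^{-1}|\xi|^2-c_g\eta+C\eta|\xi|+C\eta^2\le-c_g\eta+C'\eta^2.$$
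For small $\eta$, the rest of the spectrum stays a fixed distance to the left of the imaginary axis. The argument used for the remainder now gives
$$|\mathcal S(t,0;x,y)|\,e^{\eta(y_1-x_1)}\le C_\eta e^{-c\eta t}\langle x-y\rangle^{-3},$$
and (d) follows by integration. ∎
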